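# Minimax Geometric Inference for High-Dimensional Linear Inverse Problems with Unknown Design

Claude

*Autonomous unpublished manuscript*

## Abstract

This paper characterizes the difficulty of statistical inference in a linear inverse model with Gaussian design of unknown covariance. For any convex parameter set and any linear functional, the minimax length of a confidence interval is the modulus of continuity of the functional at $\sigma/\sqrt n+\varepsilon_n$. Here $\varepsilon_n$ is the radius at which the metric entropy of the set equals the sample size. The upper and lower bounds are dimension free. They agree up to subpolynomial factors in the length and the sample size, and we show that such a factor is unavoidable. In particular, the Donsker exponent is the threshold for root-$n$ inference. The method also settles trace regression under an exact rank constraint. For $d\times d$ matrices of rank $r\ge2$, the minimax length is $\sigma rd/n$, up to a subpolynomial factor, from the recovery threshold until $n$ is nearly $d^2$.

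## 1 Introduction

Point estimation in high-dimensional linear inverse problems has a unified theory, in which rates are read from the geometry of the parameter set. For confidence intervals there are unified procedures, but their optimality has been studied one model at a time. This paper gives a general minimax theory.

We observe $(X,Y)$ with
$$Y=XM+Z. \tag{1}$$
The rows of $X\in\mathbb R^{n\times p}$ are independent $N(0,\Sigma)$ vectors, and $Z\sim N(0,\varsigma^2I_n)$ is independent of $X$. The covariance and the noise level are unknown, subject to
$$I\preceq\Sigma\preceq\kappa I,\qquad 0<\varsigma\le\sigma. \tag{2}$$
The parameter $M$ lies in a given set $\Theta$, and the target is a linear functional $\langle v,M\rangle$. The following examples are typical.

**High-Dimensional Linear Regression.** The set $\Theta$ is an $\ell_q$ ball or an ellipsoid, and the target is a coefficient or a prediction.

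**Trace Regression.** The parameter is a $d\times d$ matrix of small nuclear norm or small rank, and the target is an entry.

**Sign Vector and Orthogonal Matrix Recovery.** After convex relaxation, $\Theta$ is a cube or a spectral norm ball.

Cai, Liang and Rakhlin (2016) treated such problems together through an atom set $\mathcal A$. Their de-biased estimator has bias of order $\sigma\gamma^2w^2/n$, where $w$ is the Gaussian width of the atoms and $\gamma$ is a local asphericity ratio. It therefore needs far more data for root-$n$ inference than consistent estimation does. In trace regression it needs more observations than the matrix has entries. Their lower bounds concern estimation of the whole parameter, which leaves two questions.

- **Statistical Question:** Which geometric quantity determines the shortest possible confidence interval? Is the additional data necessary?
- **Computational Question:** When does a simple convex program attain the optimal length?

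### 1.1 Inference for High-Dimensional Linear Inverse Problems

For a fixed design and a convex parameter set, Donoho (1994) characterized the optimal length by a modulus of continuity that depends on the design matrix. Armstrong, Kolesár and Kwon (2020) and Hirshberg and Wager (2021) develop the corresponding linear procedures. Under a random design, coverage is required only on average over $X$. Conditional lower bounds then no longer apply.

De-biasing was introduced for sparse regression by Zhang and Zhang (2014), van de Geer et al. (2014) and Javanmard and Montanari (2014). Yi and Neykov (2021) extend it to convex constraints. When $\Sigma$ is known, much smaller samples suffice (Javanmard and Montanari, 2018; Bellec and Zhang, 2023).

For unknown $\Sigma$, lower bounds are available for particular sets.

- Cai and Guo (2017) obtained the rate $n^{-1/2}+s\log p/n$ for $s$-sparse vectors with $s\le p^{1/2-c}$. Xie and Huang (2026) study general functionals in the sparse model.
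- Bradic et al. (2019) found a threshold for root-$n$ estimation under approximate sparsity.
- Lu (2026) determined the exact rate for the Euclidean ball when $p/n$ is bounded and exceeds one.

The last result is related to the observation of Kong and Valiant (2018) that polynomial approximation of $\Sigma^{-1}$ helps even when $\Sigma$ cannot be estimated. Aronow and Lopatto (2026) study the effect of an unknown design in Hölder models. The structure-agnostic lower bounds of Gu et al. (2026) are obtained by choosing a hard function class. To our knowledge, no earlier lower bound captures the cost of an unknown design for an arbitrary given convex set, and the minimax length in low-rank trace regression was not known.

### 1.2 Geometric Characterization of Statistical Inference

Let $\omega(\delta)$ be the largest change of $\langle v,M\rangle$ between two points of $\Theta$ at distance at most $\delta$. Let $\varepsilon_n$ be the smallest radius at which $e^n$ balls cover $\Theta$. Our main result is that, for convex $\Theta$, the minimax length is
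$$\omega\Big(\frac{\sigma}{\sqrt n}+\varepsilon_n\Big), \tag{3}$$
up to factors $n^{o(1)}$ in the length and in the index of $\varepsilon_n$.

For an orthogonal design, Donoho's theorem gives $\omega(\sigma/\sqrt n)$. An unknown design thus adds $\varepsilon_n$ to the noise level, and this one number accounts for all functionals. Equivalently, accuracy $\omega(\delta)$ costs about
$$\frac{\sigma^2}{\delta^2}+\log\mathcal N(\Theta,\delta)$$
observations, where $\mathcal N$ is the covering number.

### 1.3 Our Contributions

- **A minimax theory for convex sets.** Theorems 1 and 2 establish (3). They need no symmetry of $\Theta$, no sparsity of $v$ and no relation between $p$ and $n$.
- **A general lower bound technique.** We connect the target to the response through a chain of hidden directions drawn from $\Theta$. Cutting the middle link changes the regression coefficient. The cut is undetectable, because information decays along the chain much faster than the coefficient does.
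- **Exact low rank.** Theorem 3 shows that the bias $\sigma rd/n$ obtained by Cai, Liang and Rakhlin is minimax optimal under an unknown design, up to a subpolynomial factor.

### 1.4 Organization of the Paper

Section 2 defines the geometric quantities and the convex program. Section 3 states the theory for convex sets and applies it. Section 4 treats exact low rank, and Section 5 discusses limitations. The theorems are proved in Section 6, the technical lemmas in Appendix A, and the remaining statements in Appendix B.

## 2 Preliminaries and Algorithms

We write $\|\cdot\|$ for the Euclidean norm and $B_2^p$ for its unit ball. Matrix parameters are identified with vectors. The Frobenius, spectral and nuclear norms are $\|\cdot\|_F$, $\|\cdot\|_{\rm op}$ and $\|\cdot\|_*$. Total variation distance is $\mathrm{TV}$, and Kullback–Leibler divergence is $\mathrm{KL}$. Positive constants $c,C$ may change between occurrences.

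### 2.1 Minimax Length

Call $(M,\Sigma,\varsigma)$ *admissible* if $M\in\Theta$ and (2) holds. Consider the intervals that cover $\langle v,M\rangle$ with probability at least $0.95$ at every admissible parameter. Let $L_n(\Theta,v)$ be the infimum of their worst-case expected lengths.

We use the following standard **two-prior bound**. Suppose $\Pi_0$ gives probability at least $0.95$ to admissible parameters with $\langle v,M\rangle\le\theta_0$, and $\Pi_1$ does the same with $\langle v,M\rangle\ge\theta_1$. If the two mixture laws of the data are within total variation $1/4$, then
$$L_n(\Theta,v)\ge(\theta_1-\theta_0)/2. \tag{4}$$
Indeed, after conditioning the priors on these events, the distance is at most $0.35$. Under the first mixture, the interval then meets both $(-\infty,\theta_0]$ and $[\theta_1,\infty)$ with probability at least $0.9-0.35$.

### 2.2 Modulus, Entropy Numbers and Gaussian Width

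Let $\Theta$ be compact and convex, with diameter $D>0$.

**Definition 1 (Modulus of Continuity).**
$$\omega(\delta)=\sup\{\langle v,h\rangle:\ h\in\Theta-\Theta,\ \|h\|\le\delta\}.$$

The modulus is concave and nondecreasing, with $\omega(0)=0$. Hence it is subadditive, and $\omega(t\delta)\le t\,\omega(\delta)$ for $t\ge1$.

**Definition 2 (Entropy Numbers).** Let $\mathcal N(\Theta,\epsilon)$ be the least number of closed balls of radius $\epsilon$, centered in $\Theta$, that cover $\Theta$. Put
$$\varepsilon_N=\inf\{\epsilon>0:\ \log\mathcal N(\Theta,\epsilon)\le N\}.$$

The Gaussian width of a set $K$ is $w(K)=\mathbb E\sup_{x\in K}\langle g,x\rangle$, with $g$ standard Gaussian. Sudakov's inequality gives $\varepsilon_N\le Cw(\Theta)/\sqrt N$.

### 2.3 Statistical Inference via a Convex Program

Put $\mathcal X=X/\sqrt n$. Given a compact convex set $K\subset\Theta$ and $t>0$, solve
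$$\hat\ell=\min_{a\in\mathbb R^n,\ b\in\mathbb R}\Big\{\sup_{x\in K}\big|\langle a,\mathcal Xx\rangle+b-\langle v,x\rangle\big|+t\|a\|\Big\}, \tag{5}$$
and set $\hat\theta=\langle\hat a,Y\rangle/\sqrt n+\hat b$. For $K=\Theta$ this is an affine estimator of the type studied by Donoho (1994). To attain (3), we take $K$ to be the convex hull of a net of $\Theta$ and treat the approximation error as noise.

## 3 Geometric Theory: Convex Setting

Throughout this section, $\Theta\subset\mathbb R^p$ is compact and convex, and $v\in\mathbb R^p$ is arbitrary.

### 3.1 Geometric Upper Bound

**Theorem 1 (Upper Bound).** There are universal constants $C,n_0$ such that, for $n\ge n_0$,
$$L_n(\Theta,v)\le C\Big\{\omega\Big(\frac\sigma{\sqrt n}\Big)+\sqrt\kappa\,\log n\cdot\omega(\varepsilon_{n/200})\Big\}.$$
The bound is attained by a fixed-length interval centered at a solution of (5).

The choice $K=\Theta$ needs no net, and its performance is governed by the Gaussian width. Bounds of the following type are known in substance. We record the version that we need.

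**Proposition 1 (Width Bound).** Let $n\ge n_0$, and let $r_n>0$ satisfy
$$w\big((\Theta-\Theta)\cap r_nB_2^p\big)\le r_n\sqrt{n/\kappa}\,/8.$$
Then (5) with $K=\Theta$ gives an interval of length $\omega(\max\{r_n,12\sigma/\sqrt n\})$ and coverage at least $0.99$. If $\Theta$ is a translate of $R\,\mathrm{conv}(\mathcal A)$ with $\mathcal A$ symmetric, one may take $r_n=16Rw(\mathcal A)\sqrt{\kappa/n}$.

### 3.2 Minimax Lower Bound

**Theorem 2 (Lower Bound).** For every $A\ge1$ there are constants $C_1,n_0$, depending only on $A$, with the following property. Let $n\ge n_0$, $\kappa\ge2$ and $D\le n^A\sigma$. Put
$$\Lambda=\Big(\kappa\,\log n\cdot\exp\big(\kappa^{-1/4}\sqrt{\log n}\big)\Big)^{C_1}.$$
Then, for a universal $c>0$,
$$L_n(\Theta,v)\ge c\,\omega\Big(\frac{\sigma}{\sqrt n}+\frac{\varepsilon_{\Lambda n}}{\Lambda}\Big).$$
The bound remains true if the noise level is known to equal $\sigma$.

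For fixed $\kappa$, we have $\Lambda=\exp(O(\sqrt{\log n}))=n^{o(1)}$. For $\kappa=\log^2n$, the factor $\Lambda$ is a power of $\log n$. The first of these orders cannot be improved.

**Proposition 2 (Necessity of the Factor $\Lambda$).** Fix $\kappa\ge2$. Let $\sigma=1$, $\|v\|=1$ and $\Theta=B_2^p$, with $p=\lfloor n\exp(\sqrt{\log n}/4)\rfloor$. Then $\varepsilon_N\ge1/e$ for all $N\le p$, but for large $n$,
$$L_n(\Theta,v)\le C\exp(-\sqrt{\log n}/\kappa).$$
Thus Theorem 2 fails with any $\Lambda=\exp(o(\sqrt{\log n}))$.

Theorem 2 rests on three lemmas. The first finds, on any set of large entropy, a prior that resembles a Gaussian vector in dimension $N$.

**Lemma 1 (Gaussian-like Prior).** Let $S\subset\mathbb R^p$ be finite, with $|S|\ge2$ and all pairwise distances in $[\epsilon,D]$. Put $H=\log|S|$. Suppose $N\ge12$ and
$$H\ge2+N\log(4D\sqrt H/\epsilon).$$
Then there are a point $x_0\in\mathrm{conv}(S)$, a number $R\ge\epsilon\sqrt{N/(8H)}$ and a random vector $u$ with $x_0+Ru\in S$ and $\|u\|^2\le2$. For an independent copy $u'$ and every $b\in\mathbb R^p$,
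$$\mathbb E\exp\big(N\langle u,u'\rangle^2/8\big)\le3, \tag{6}$$
$$\mathbb E(\|u\|^2-1)^2\le12/N,\qquad \mathbb E\langle u,b\rangle^2\le2\|b\|^2/N. \tag{7}$$

We next define a *chain*. Let $k=2l\ge2$, and let $f_0,\dots,f_k$ be the standard basis of $\mathbb R^{k+1}$. For a *state* $s\in\{0,1\}$, put
$$b_j^s=f_{j-1}-f_j\quad(j\ne l),\qquad b_l^s=f_{l-1}-sf_l.$$
Given $U=(u_0,\dots,u_k)\in\mathbb R^{p\times(k+1)}$, vectors $\xi_1,\dots,\xi_{k+1}\in\mathbb R^n$ and $\lambda,\beta>0$, define
$$X^s=G+\lambda\sum_{j=1}^k\xi_j(Ub_j^s)^\top+\beta\,\xi_{k+1}u_k^\top, \tag{8}$$
where $G$ is a standard Gaussian $n\times p$ matrix. In state $0$, the link between $\xi_l$ and $u_l$ is cut.

**Lemma 2 (The Cut Is Undetectable).** Fix $u_0$ and $\xi_{k+1}$ with $\|u_0\|^2\le2$ and $\|\xi_{k+1}\|^2\le2n$. Let $G,\xi_1,\dots,\xi_k,u_1,\dots,u_k$ be independent. Assume that $\xi_1,\dots,\xi_k$ are standard Gaussian, and that each of $u_1,\dots,u_k$ satisfies (6) with the same $N\ge n$. Suppose $\lambda^2,\beta^2\le\kappa$, and that $\rho=100k\kappa\sqrt{n/N}$ satisfies $\rho^kN\le1$. Then
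$$\mathrm{TV}(X^0,X^1)\le\sqrt\rho+2ke^{-n/8}.$$

**Lemma 3 (The Cut Changes the Coefficients).** Put
$$B_s=I+\lambda^2\sum_{j=1}^kb_j^s(b_j^s)^\top,\qquad c^s=B_s^{-1}f_k,\qquad\eta=\frac{e^{-k/\lambda}}{k+1}.$$
Then $\|B_s-I\|_{\rm op}\le4\lambda^2$, each $c^s$ is a probability vector, and
$$c_0^0=0,\qquad c_0^1\ge\eta,\qquad c_k^0-c_k^1\ge\eta^2.$$

### 3.3 Universality of the Geometric Characterization

Consider a sequence of problems with $n\to\infty$, fixed $\kappa\ge2$ and $D\le n^{O(1)}\sigma$. Write $a_n\approx b_n$ if $a_n=n^{o(1)}b_n$.

**Corollary 1 (Donsker Threshold).** Suppose $\varepsilon_N\approx\sigma n^{-\alpha}$ whenever $N\approx n$. Then, uniformly in $v$,
$$L_n(\Theta,v)\approx\omega\big(\sigma n^{-\min(\alpha,1/2)}\big).$$

Suppose $\omega(\delta)\asymp\delta$ at these scales, so that the constraint alone does not determine the functional. Then the root-$n$ exponent is attainable if and only if $\alpha\ge1/2$. The boundary is the entropy growth $\log\mathcal N(\Theta,\epsilon)\asymp(\sigma/\epsilon)^2$ familiar from Donsker's theorem.

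**Corollary 2 (Examples).** In each of the following cases, $L_n(\Theta,v)\approx\omega(\sigma/\sqrt n+\delta_n)$ uniformly in $v$. The constants $c,C,\alpha>0$ and $q\in[1,2]$ are fixed.

| Parameter set | Range | $\delta_n$ |
|---|---|---|
| $\ell_q$ ball of radius $R$ | $n^{1+c}\le p\le n^C$ | $Rn^{1/2-1/q}$ |
| Nuclear norm ball of radius $R$ in $\mathbb R^{d\times d}$ | $d\le n\le d^{2-c}$ | $R\sqrt{d/n}$ |
| Cube or spectral norm ball of circumradius $R$ | $p\ge n^{1+c}$ | $R$ |
| Ellipsoid with semi-axes $Rj^{-\alpha}$ | $p\ge n^{1+c}$ | $Rn^{-\alpha}$ |

For the $\ell_1$ and nuclear norm balls, Proposition 1 attains these rates by a convex program of polynomial size. For the cube and the spectral norm ball, the data shorten the trivial interval by at most a subpolynomial factor, whatever the functional.

The ellipsoid shows why the characterization uses entropy and not Gaussian width. If $\alpha<1/2$ and $p^{1-2\alpha}\gg n$, then $w(\Theta)\gg R\sqrt n$ and Proposition 1 gives nothing. The entropy bound still yields $\delta_n=Rn^{-\alpha}$.

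## 4 Geometric Theory: Exact Low Rank

The priors in Theorem 2 use convex combinations, which destroy exact low complexity. For matrices, the chain can be modified to preserve the rank. Let $\Theta_r$ be the set of $d\times d$ matrices of rank at most $r$.

**Theorem 3 (Trace Regression).** Fix $\kappa\ge2$. There are constants $C,n_0$, depending only on $\kappa$, with the following property. Let $v$ have rank one and $\|v\|_F=1$. Suppose $n\ge n_0$, $r\ge2$ and
$$Crd\le n\le d^2e^{-10\sqrt{\log n}}.$$
Then
$$e^{-10\sqrt{\log n}}\,\frac{\sigma rd}{n}\le L_n(\Theta_r,v)\le C\,\frac{\sigma rd}{n}.$$
The upper bound is attained by two convex programs of polynomial size.

The whole matrix can be estimated consistently once $n\gg rd$. By Theorem 3, root-$n$ inference for one entry is impossible for $Crd\le n\le d^{2-c}$, even at rank two. For $n\ge2d^2$, least squares gives length of order $\sigma/\sqrt n$. The need for roughly $d^2$ observations, noticed by Cai, Liang and Rakhlin for their procedure, is therefore intrinsic when the design is unknown.

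## 5 Discussion

Three limitations remain. First, the bounds match up to subpolynomial factors and not up to constants. Proposition 2 shows that (3) cannot hold up to constants, so a sharper formula would need more information about $\Theta$.

Second, the net in Theorem 1 has exponential size. We obtain efficient optimal procedures when the width and entropy bounds agree and (5) is tractable, but not in general.

Third, Theorem 3 uses the unknown noise level in (2), as in the formulation of Cai and Guo (2017). It also uses the rotational symmetry of rank-one matrices. We do not claim it for other non-convex atomic models.

## 6 Proofs

We prove the upper bounds first, then Theorem 2, and finally Theorem 3.

### 6.1 Proofs of Theorem 1 and Proposition 1

Minimizing over $b$ turns the supremum in (5) into $\frac12\sup_{h\in K-K}\langle v-\mathcal X^\top a,h\rangle$. Since $K-K$ is compact and convex, the minimax theorem gives
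$$2\hat\ell=\sup\{\langle v,h\rangle:\ h\in K-K,\ \|\mathcal Xh\|\le2t\}. \tag{9}$$
Also, $\hat a$ depends only on $X$. Hence $|\langle\hat a,Z\rangle|\le3\sigma\|\hat a\|$ with probability at least $0.995$.

**Proof of Theorem 1.** Put $\epsilon=2\varepsilon_{n/200}$. Choose an $\epsilon$-net $S\subset\Theta$ with $\log|S|\le n/200$. Take
$$K=\mathrm{conv}(S),\qquad t=3\sigma/\sqrt n+2\sqrt\kappa\,\epsilon.$$
The singular values of a standard Gaussian $n\times3$ matrix lie in $[\sqrt n/2,2\sqrt n]$ with probability at least $1-2e^{-n/32}$, for $n\ge48$. A union bound shows that, with probability at least $1-2e^{-n/64}$,
$$\tfrac12\|x\|\le\|\mathcal Xx\|\le2\sqrt\kappa\,\|x\|\quad\text{on the span of any three points of }S. \tag{10}$$

Fix $x\in S$ with $\|M-x\|\le\epsilon$. With probability at least $1-e^{-n/2}$, we have $\|\mathcal X(M-x)\|\le2\sqrt\kappa\,\epsilon$. Moreover,
$$\hat\theta-\langle v,M\rangle=\big(\langle\hat a,\mathcal Xx\rangle+\hat b-\langle v,x\rangle\big)+\big\langle\hat a,\mathcal X(M-x)+Z/\sqrt n\big\rangle-\langle v,M-x\rangle.$$
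So with probability at least $0.95$, (10) holds and $|\hat\theta-\langle v,M\rangle|\le\hat\ell+\omega(\epsilon)$. It remains to bound $\hat\ell$ under (10).

Put $J=\lceil\log_2(n+2)\rceil$. We claim that for each $x\in K$ there is $z\in S$ with
$$\|\mathcal X(x-z)\|\le2\sqrt\kappa\,J\epsilon,\qquad|\langle v,x-z\rangle|\le J\omega(\epsilon). \tag{11}$$
The argument is the dyadic one from the theory of approximate convexity, which originates with Hyers and Ulam (1952). Only $(\mathcal Xx,\langle v,x\rangle)\in\mathbb R^{n+1}$ matters in (11). By Carathéodory's theorem, we may therefore assume that $x$ is a convex combination of $2^J$ points of $S$.

We prove (11) with $j$ in place of $J$ for combinations of $2^j$ points. The case $j=0$ is trivial. For $j\ge1$, write $x=\mu x'+(1-\mu)x''$, where $x'$ and $x''$ each use $2^{j-1}$ points. Let $z',z''$ be their approximants. The point $\mu z'+(1-\mu)z''$ lies in $\Theta$, so it is within $\epsilon$ of some $z\in S$. The difference lies in the span of $z,z',z''$. By (10), the two errors grow by at most $2\sqrt\kappa\,\epsilon$ and $\omega(\epsilon)$. This proves the claim.

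Now let $x,x'\in K$ satisfy $\|\mathcal X(x-x')\|\le2t$. By (10) and (11), their approximants satisfy $\|z-z'\|\le4t+8\sqrt\kappa J\epsilon$. Hence (9) gives
$$2\hat\ell\le\omega(4t+8\sqrt\kappa J\epsilon)+2J\omega(\epsilon).$$
The theorem follows from the properties of $\omega$. ∎

**Proof of Proposition 1.** Gordon's (1988) inequality states that, for a closed subset $\Omega$ of the unit sphere and a standard Gaussian matrix $G$ with $n$ rows,
$$\mathbb P\Big(\min_{x\in\Omega}\|Gx\|<\frac n{\sqrt{n+1}}-w(\Omega)-y\Big)\le e^{-y^2/2}.$$
Let $\Omega$ consist of the vectors $\Sigma^{1/2}h/\|\Sigma^{1/2}h\|$ with $h\in\Theta-\Theta$ and $\|h\|=r_n$. Then
$$\Omega\subset r_n^{-1}\Sigma^{1/2}\big((\Theta-\Theta)\cap r_nB_2^p\big),$$
so $w(\Omega)\le\sqrt n/8$ by the Sudakov–Fernique inequality. Take $y=\sqrt n/4$. With probability at least $1-e^{-n/32}$,
$$\|\mathcal Xh\|\ge\|h\|/2\quad\text{for all }h\in\Theta-\Theta\text{ with }\|h\|\ge r_n. \tag{12}$$
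With $t=3\sigma/\sqrt n$, (9) gives $2\hat\ell\le\omega(\max\{r_n,4t\})$. On the noise event above, $|\hat\theta-\langle v,M\rangle|\le\hat\ell$. The last assertion follows from $w(\Theta-\Theta)=2Rw(\mathcal A)$. ∎

### 6.2 Proof of Theorem 2

Constants in this proof may depend on $A$. We take $C_1$ large, and then $n_0$ large.

**Step 1: Reductions.** Take $\Sigma=I$ and $\varsigma=\sigma$. Two parameters at distance at most $\sigma/(2\sqrt n)$ give data laws with $\mathrm{KL}\le1/8$. By Pinsker's inequality and (4), $L_n\ge\omega(\sigma/\sqrt n)/4$.

Put $\delta=\varepsilon_{\Lambda n}/\Lambda$. It remains to prove $L_n\ge\omega(\delta)/8$ when $\delta\ge\sigma/\sqrt n$ and $\omega(\delta)>0$. In this case
$$\Lambda\le D/\delta\le n^{A+1}.$$
Choose $M_0,M_0+h\in\Theta$ with $\|h\|\le\delta$ and $\langle v,h\rangle=\omega(\delta)$.

Put $\epsilon=\varepsilon_{\Lambda n}/2$. A maximal $\epsilon$-separated subset of $\Theta$ has more than $e^{\Lambda n}$ points. The range of $\langle v,\cdot\rangle$ on $\Theta$ has length $\omega(D)\le n^{A+1}\omega(\delta)$. By the pigeonhole principle, there is an $\epsilon$-separated set $S\subset\Theta$ with $\Lambda n/2\le H=\log|S|\le\Lambda n$ and
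$$|\langle v,x-x'\rangle|\le\omega(\delta)/2\quad\text{for all }x,x'\in\mathrm{conv}(S). \tag{13}$$
Since $4D\sqrt H/\epsilon\le n^C$, Lemma 1 applies with $N=cH/\log n$. It gives $x_0$, $R$ and $u$, with
$$R\ge c\Lambda\delta/\sqrt{\log n},\qquad c\Lambda n/\log n\le N\le n^{A+2}.$$

**Step 2: Parameters.** Write $\Lambda=F^{C_1}$, and set
$$\lambda^2=\kappa/20,\qquad\beta=1/4,\qquad k=2\lceil\kappa^{1/4}\sqrt{\log n}\rceil,\qquad Q=1+\lceil80A\eta^{-2}\log n\rceil.$$
Then $k+1\le F$, $k/\lambda\le18\log F$ and $k\log F\ge2\log n$. Therefore
$$\eta^{-1}\le F^{19},\qquad Q\le F^{40},\qquad\rho=100k\kappa\sqrt{n/N}\le F^{-C_1/4},\qquad\rho^kN\le1. \tag{14}$$

Using Lemma 3, define
$$E_s=B_s-I+\beta^2f_kf_k^\top,\qquad\gamma^s=\frac{\beta c^s}{1+\beta^2c_k^s},\qquad\nu_s^2=\frac1{1+\beta^2c_k^s}.$$
These satisfy
$$(I+E_s)\gamma^s=\beta f_k,\qquad\beta\gamma_k^s+\nu_s^2=1. \tag{15}$$
The entries of $\gamma^s$ are nonnegative and sum to at most one. Also $\gamma^0_0=0$, $\gamma_0^1\ge\eta/5$ and
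$$q:=\nu_1/\nu_0\ge1+\eta^2/40.$$

**Step 3: The priors.** We use $Q+1$ chains, indexed by $g\in\{1,\dots,Q,\star\}$. Chain $\star$ moves the functional. The other chains serve to hide a change in the noise level.

Each chain has a matrix $U_g$ with $k+1$ columns. The column of $U_\star$ with index $0$ is $h/\|h\|$. All other columns are independent copies of $u$. Put
$$\tau_\star=\tau_Q=\frac{\|h\|}{2\gamma_0^1},\qquad\tau_g=q^{\,g-Q}\tau_Q\quad(1\le g\le Q).$$
Then
$$\sum_g\tau_g\le C\delta\eta^{-3}\le\min\{R/2,D\},\qquad\tau_1\le n^{-A}\tau_Q\le\sigma.$$
For a vector of states $\mathbf s=(s_g)$, define
$$\Sigma(\mathbf s)=I+\sum_gU_gE_{s_g}U_g^\top,\qquad M(\mathbf s)=\frac{M_0+x_0}2+\sum_g\tau_gU_g\gamma^{s_g}.$$
The coefficients of the copies of $u$ are nonnegative and sum to at most $R/2$. Hence
$$M(\mathbf s)=\tfrac12(M_0+s_\star h)+\tfrac12x\quad\text{for some }x\in\mathrm{conv}(S). \tag{16}$$
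In particular, $M(\mathbf s)\in\Theta$.

Let $W$ collect the columns of all the $U_g$, and put $\Delta=\|W^\top W-I\|_F$. By (7), $\mathbb E\Delta\le CQk/\sqrt N$. When $\Delta\le1$,
$$I\preceq\Sigma(\mathbf s)\preceq\{1+2(4\lambda^2+\beta^2)\}I\preceq\kappa I.$$
Let $P(\mathbf s,\varsigma)$ be the law of the data at noise level $\varsigma$, averaged over $W$.

**Step 4: Switching one chain.** Let $\mathbf s^0$ and $\mathbf s^1$ differ only in the state of chain $g$, which is $0$ and $1$ respectively. We claim that
$$\mathrm{TV}\big(P(\mathbf s^0,\tau_g\nu_0),P(\mathbf s^1,\tau_g\nu_1)\big)\le\sqrt\rho+(2k+1)e^{-n/8}+C\kappa\sqrt n\,\mathbb E\Delta. \tag{17}$$

Reveal the other chains. Write $U=U_g$ and $M(\mathbf s^s)=M'+\tau_gU\gamma^s$. The vector $M'$ is now known and is the same in both states. Replace $Y$ by $\tilde Y=(Y-XM')/\tau_g$. Given $W$, the rows of $(X,\tilde Y)$ are independent and Gaussian with covariance $\Gamma$. We compare $\Gamma$ with $\Gamma'$, where
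$$\Gamma=\begin{pmatrix}\Sigma&\Sigma U\gamma^s\\(\Sigma U\gamma^s)^\top&(U\gamma^s)^\top\Sigma U\gamma^s+\nu_s^2\end{pmatrix},\qquad\Gamma'=\begin{pmatrix}\Sigma&\beta u_k\\\beta u_k^\top&1\end{pmatrix}.$$

Write $\Sigma=I+WEW^\top$, with $E$ block diagonal and $\|E\|_{\rm op}\le\kappa$. Let $\bar\gamma$ be $\gamma^s$ padded with zeros. By (15),
$$\Sigma U\gamma^s=\beta u_k+WE(W^\top W-I)\bar\gamma.$$
Together with the second identity in (15), this gives $\|\Gamma-\Gamma'\|_F\le C\kappa\Delta$ when $\Delta\le1$. On the same event $\Gamma\succeq cI$, because its quadratic form at $(a,b)$ is at least $\|a+bU\gamma^s\|^2+b^2\nu_s^2$. By the Gaussian KL formula and Pinsker's inequality, replacing $\Gamma$ by $\Gamma'$ in all $n$ rows costs at most $C\kappa\sqrt n\,\Delta$ in total variation. This bound holds trivially when $\Delta>1$.

The matrix $\Gamma'$ is exactly the row covariance of $(X^s+X',\xi_{k+1})$. Here $X^s$ is (8) with standard Gaussian $\xi_1,\dots,\xi_{k+1}$. The matrix $X'$ is independent and Gaussian, with row covariance $\sum_{g'\ne g}U_{g'}E_{s_{g'}}U_{g'}^\top$. Its law does not depend on $s$ or $U$.

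Condition on $X'$, $u_0$ and $\xi_{k+1}$. Since $\mathbb P(\|\xi_{k+1}\|^2>2n)\le e^{-n/8}$, Lemma 2 proves (17).

**Step 5: Conclusion.** Start with $s_\star=1$, all other states $0$, and noise level $\tau_1\nu_0$. Since $\tau_g\nu_1=\tau_{g+1}\nu_0$, each of the following $2Q$ switches has the form (17).

1. Switch chains $1,\dots,Q$ to state $1$, in this order. The noise level becomes $\tau_Q\nu_1$.
2. Switch chain $\star$ to state $0$. The noise level becomes $\tau_Q\nu_0=\tau_{Q-1}\nu_1$.
3. Switch chains $Q-1,\dots,1$ to state $0$, in this order. The noise level returns to $\tau_1\nu_0$.

By (14) and (17), the first and last laws are at total variation distance at most
$$CQ^2\sqrt\rho+n^{A+1}e^{-n/8}\le1/4.$$
Both have noise level $\tau_1\nu_0\le\sigma$. Adding independent noise raises it to exactly $\sigma$ and does not increase the distance.

Both priors are admissible on $\{\Delta\le1\}$, which has probability at least $0.95$. By (13) and (16), their values of $\langle v,M\rangle$ are separated by at least $\omega(\delta)/2-\omega(\delta)/4$. Now (4) gives $L_n\ge\omega(\delta)/8$. ∎

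### 6.3 Proof of Theorem 3

By scaling, assume $\sigma=1$.

**Upper bound.** Split the sample in half, and write $n$ for the size of each half. On the first half, let $\hat M$ minimize $\|M'\|_*$ subject to $\|X^\top(Y-XM')/n\|_{\rm op}\le\lambda_n$.

We use the deterministic bound of Cai, Liang and Rakhlin (2016). Suppose $\|X^\top Z/n\|_{\rm op}\le\lambda_n$, and $\|\mathcal Xh\|\ge\phi\|h\|_F$ whenever $\|h\|_*\le\sqrt{8r}\|h\|_F$. Then
$$\|\hat M-M\|_*\le16r\lambda_n/\phi^2.$$
The unit nuclear norm ball has Gaussian width at most $2\sqrt d$. Conditioning on $Z$ gives $\mathbb E\|X^\top Z/n\|_{\rm op}\le2\sqrt{\kappa d/n}$. So the first hypothesis holds with probability at least $0.99$ for $\lambda_n=C\sqrt{d/n}$. For $n\ge Crd$, the second holds with $\phi=1/2$ and probability at least $0.99$, by (12) with $r_n=1$.

Thus $\|\hat M-M\|_*\le R:=Cr\sqrt{d/n}$ with probability at least $0.98$. On the second half, apply Proposition 1 to the nuclear norm ball of radius $R$ about $\hat M$. The length is at most $C(n^{-1/2}+rd/n)\le Crd/n$.

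**Lower bound.** It suffices to treat $\kappa=2$. By rotation, let $\langle v,M\rangle=M_{11}$. All random matrices below lie in the complementary $(d-1)\times(d-1)$ block. We write $d$ for $d-1$, which affects only constants. Put
$$F=e^{\sqrt{\log n}},\qquad k=2\lceil\sqrt{\log n}\rceil.$$

Call $a=xy^\top$ a *uniform atom* if $x,y$ are independent and uniform on unit spheres of subspaces of dimension at least $d/2$. For two independent atoms with the same law, the moments of a spherical coordinate give
$$\mathbb E|\langle a,a'\rangle|^i\le i!\,(C/d)^i,\qquad i\ge1. \tag{18}$$

**Step 0: Ranks $2\le r<200k$.** Here we use the argument of Cai and Guo (2017). Let $a$ be a uniform atom, let $f=(v,1)$ and $\tilde a=(a,0)$, and put $\theta^2=cd/n$. Compare the row covariances $I$ and $I+\theta(f\tilde a^\top+\tilde af^\top)$ for $(X,Y)$. The second moment of the mixture likelihood ratio is
$$\mathbb E(1-2\theta^2\langle a,a'\rangle)^{-n}.$$
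By (18), this is at most $5/4$ for small $c$. The regression coefficients are $0$ and $\theta(a-\theta v)/(1-\theta^2)$. After multiplying the design by $\sqrt{3/2}$, both models are admissible. So (4) gives $L_n\ge cd/n$, which suffices.

From now on, $r\ge200k$.

**Step 1: A low-rank prior.** Take $\lambda^2=1/10$ in Lemma 3, and write $c_j=c_j^1$. Then $\eta\ge F^{-7}$. Put
$$Q=\Big\lfloor\frac r{200k}\Big\rfloor,\qquad m'=\Big\lceil\frac{F^2n}{Qd}\Big\rceil,\qquad m=Q(m'+1),\qquad\beta=\frac1{3k^4m'}.$$
Then $m'\ge F^2$, $F^2n\le md\le3F^2n$ and $m/d\le CF^{-8}$.

Let $P_i$ be the Legendre polynomials. Define a law $\mu$ as follows. With probability $1-1/m'$, take $t=-\beta$. Otherwise draw $t\in[-1,1]$ from the density
$$\frac12\Big\{1+(m'-1)\sum_{i<k,\ i\text{ odd}}(2i+1)P_i(\beta)P_i(t)\Big\}.$$
This is nonnegative, because $|P_i|\le1$ and, for odd $i$, $|P_i(\beta)|\le i^2\beta$. Orthogonality gives $\mathbb E_\mu P_i(t)=0$ for odd $i<k$. So $\mu$ and its symmetrization $\tilde\mu$ have the same moments up to order $k$.

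Independently for each $j=1,\dots,k$, construct $(u_j,\zeta_j)$ as follows.

- Draw independent Haar matrices $V,V'\in SO(d)$. Let $a_i$ be the outer product of their $i$th columns, for $i\le m$.
- Divide these $m$ indices into $Q$ blocks. Each block has $m'$ *ordinary* indices and one *balancing* index.
- Give the ordinary indices independent weights $t_i\sim\mu$. Choose each balancing weight so that the weights in its block sum to zero.
- Put $u_j=m^{-1/2}\sum_ia_i$ and $\zeta_j=m^{-1/2}\sum_it_ia_i$.

Then $\|u_j\|=1$ and $\langle u_j,\zeta_j\rangle=0$. In one block, the sum of the ordinary $|t_i|$ is stochastically at most $1+\mathrm{Bin}(m',1/m')$. So with probability at least $1-n^{-3}$,
$$\text{all these block sums are at most }\log^2n. \tag{19}$$
This remains true if some weights are drawn from $\tilde\mu$.

The two priors have $u_0=v$ and $u_0=-v$. For each, set
$$\zeta=\sum_{j=1}^kc_j\zeta_j,\qquad z=\beta u_k+\zeta,\qquad\Sigma_0=I+U(B_1-I)U^\top,$$
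$$\Sigma=\Sigma_0+zz^\top,\qquad\varsigma^2=(1+z^\top\Sigma_0^{-1}z)^{-1},\qquad M=\varsigma^2(\beta Uc^1+\zeta).$$
In $\beta u_j+\zeta_j$, every atom with $t_i=-\beta$ cancels. The expected number of remaining atoms, over all $j$, is at most $2kQ\le r/100$. Hence $\mathrm{rank}(M)\le r$ with probability at least $0.99$.

By isotropy and $\langle u_j,\zeta_j\rangle=0$,
$$\mathbb E\big(\|U^\top U-I\|_F+\|U^\top\zeta\|\big)\le Ck/d=o(n^{-1/2}). \tag{20}$$
Under (19), $\|\zeta_j\|^2\le2\log^4n/m'=o(1)$. So with probability tending to one, $\|U\|_{\rm op}^2\le2$, $I\preceq\Sigma\preceq2I$ and $1/2\le\varsigma^2\le1$.

Finally, $\langle v,M\rangle=\pm\varsigma^2\beta c_0$ and $\beta c_0\ge c\,rd/(k^5F^9n)$. By (4), it suffices to show that the two data laws are at distance $o(1)$.

**Step 2: Passing to a chain.** Consider the data
$$X=X^1+\xi_{k+1}\zeta^\top,\qquad Y=\xi_{k+1}, \tag{21}$$
with $X^1$ from (8) and standard Gaussian $\xi_j$. Given $U$ and $\zeta$, this is model (1) with the same $\Sigma$ and $\varsigma$ as above, and with coefficient $\tilde M=\varsigma^2\Sigma_0^{-1}z$. We have
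$$\Sigma_0(\beta Uc^1+\zeta)-z=U(B_1-I)\big\{\beta(U^\top U-I)c^1+U^\top\zeta\big\}.$$
By (20), $n\|M-\tilde M\|^2\to0$ in probability. So each data law from Step 1 is within $o(1)$ of the corresponding law (21).

**Step 3: Symmetrizing the weights.** In (21), replace $\mu$ by $\tilde\mu$ for one ordinary weight $t$ at a time. We use moment matching, as in Cai and Low (2011).

Reveal all the $\xi_j$ and all other ordinary weights. Also reveal the singular vectors of all atoms, except the current atom and the balancing atom of its block. Outside an event of probability $2n^{-3}$, the revealed weights obey (19) and every $\|\xi_j\|^2\le2n$.

After subtracting known terms, we observe $G+\mathsf S$, where
$$\mathsf S=m^{-1/2}\big(y_1(t)a_1^\top+y_2(t)a_2^\top\big).$$
Here $a_1,a_2$ are the two hidden atoms, and each is marginally a uniform atom on the same pair of subspaces. The vectors $y_1(t),y_2(t)\in\mathbb R^n$ are affine in $t$, with squared norms at most $Cn\log^4n$.

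Let $g_\mu$ and $g_{\tilde\mu}$ be the two densities of $G+\mathsf S$, and let $g_0$ be the density of $G$. Then
$$\int\frac{(g_\mu-g_{\tilde\mu})^2}{g_0}=\iint\mathbb E\,e^{\langle\mathsf S,\mathsf S'\rangle}\,d(\mu-\tilde\mu)(t)\,d(\mu-\tilde\mu)(t'),$$
where $\mathsf S'$ uses $t'$ and an independent copy of the two atoms.

Expand the exponential. Its $i$th term is a polynomial of degree at most $i$ in $t$, so the terms with $i\le k$ vanish. By (18) and Minkowski's inequality, the rest is at most
$$4\sum_{i>k}\Big(\frac{Cn\log^4n}{md}\Big)^i\le n^{-4+o(1)}.$$
By Cauchy–Schwarz, each replacement costs $n^{-2+o(1)}$ in total variation. There are at most $km\le kn$ replacements, so the total cost is $o(1)$.

The weights of each block are now symmetric under a common sign change. The law of the atoms is also invariant under sign changes. We may therefore generate the same joint law by
$$\zeta_j=m^{-1/2}\sum_it_ia_i,\qquad u_j=m^{-1/2}\sum_{\text{blocks }\mathcal B}\epsilon_{\mathcal B}\sum_{i\in\mathcal B}a_i, \tag{22}$$
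with independent uniform signs $\epsilon_{\mathcal B}$. In particular, $(u_j,\zeta_j)$ and $(-u_j,\zeta_j)$ have the same law.

**Step 4: Revealing the side information.** By splitting the Gaussian noise, write (21) as
$$X=2^{-1/2}\tilde X^1+(2k)^{-1/2}\sum_{j=1}^kS_j,\qquad S_j=\sqrt{2k}\,c_j\xi_{k+1}\zeta_j^\top+G_j.$$
Here $\tilde X^s$ is (8) with parameters $\sqrt2\lambda$ and $\sqrt2\beta$, and the $G_j$ are independent standard Gaussian matrices.

Reveal $\xi_{k+1}$, the weights, the signs and all the $S_j$. The $u_j$ remain independent. We show that, with probability tending to one, all their conditional laws satisfy (6) with $N=md/30$. We may assume (19) and $\|\xi_{k+1}\|^2\le2n$.

Fix $j$, and let $T=\mathrm{diag}(t_1,\dots,t_m,0,\dots,0)$. A sufficient statistic for $(V,V')$ is
$$O=S_j^\top\xi_{k+1}/\|\xi_{k+1}\|=\vartheta\,VTV'^\top+\tilde G.$$
Here $\tilde G$ is a standard Gaussian $d\times d$ matrix, and $\vartheta^2\le4kn/m\le4kd/F^2$. Thus $\vartheta\|T\|_{\rm op}=o(\sqrt d)$. Also $\|O\|_{\rm op}\le4\sqrt d$ with probability at least $1-e^{-d/2}$.

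*Concentration.* The posterior density of $(V,V')$ with respect to Haar measure is proportional to $\exp(\vartheta\langle O,VTV'^\top\rangle)$. Along a geodesic $x\mapsto(Ve^{xP},V'e^{xP'})$, the second derivative of the exponent is at most
$$\vartheta\|O\|_{\rm op}\|T\|_{\rm op}(\|P\|_F+\|P'\|_F)^2.$$
So its Hessian is $o(d)$ in the Frobenius metric. The Ricci curvature of $SO(d)^2$ in this metric is $(d-2)/4$.

We use the Bakry–Émery criterion with Herbst's argument (Anderson, Guionnet and Zeitouni, 2010, Sections 2.3 and 4.4). If the Ricci tensor minus the Hessian of the log-density is at least $K_0>0$, then every Lipschitz function $f$ satisfies $\mathbb Ee^{f-\mathbb Ef}\le\exp(\|f\|_{\rm Lip}^2/2K_0)$.

Here we may take $K_0=d/5$. The function $\langle b,u_j\rangle$ is $\sqrt{2/m}\,\|b\|$-Lipschitz. With $\bar u$ the posterior mean of $u_j$, we obtain
$$\mathbb E_{\rm post}\,e^{\langle b,u_j-\bar u\rangle}\le e^{5\|b\|^2/(md)}. \tag{23}$$

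*The posterior mean.* For a uniform atom $a$, let $\psi(x)=\mathbb E\|\mathbb E[a\mid\sqrt x\,a+\tilde G]\|^2$. This function is nondecreasing. The I-MMSE identity (Guo, Shamai and Verdú, 2005) gives
$$\mathrm{KL}(\sqrt x\,a+\tilde G\,\|\,\tilde G)=\tfrac12\int_0^x\psi.$$
By (18) and symmetry, for $x\le cd$,
$$\tfrac12x\psi(x)\le\mathrm{KL}(\sqrt{2x}\,a+\tilde G\,\|\,\tilde G)\le\log\mathbb Ee^{2x\langle a,a'\rangle}\le Cx^2/d^2.$$

Let $\bar a_i$ be the posterior mean of $a_i$. Revealing the singular vectors of the other atoms can only increase $\mathbb E\|\bar a_i\|^2$. Hence
$$\mathbb E\|\bar a_i\|^2\le\psi(\vartheta^2t_i^2)\le Ct_i^2/d.$$
The signs in (22) are independent of $O$. By Minkowski's inequality and (19),
$$\mathbb E\|\bar u\|^2=\frac1m\sum_{\mathcal B}\mathbb E\Big\|\sum_{i\in\mathcal B}\bar a_i\Big\|^2\le\frac{CQ\log^4n}{md}\le\frac1d.$$
By Markov's inequality, $\|\bar u\|^4\le1/(md)$ for all $j$, except with probability $k\sqrt{m/d}=o(1)$.

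For two independent posterior draws $u,u'$, write
$$\langle u,u'\rangle=\langle u-\bar u,u'\rangle+\langle\bar u,u'-\bar u\rangle+\|\bar u\|^2.$$
By (23), $\mathbb E_{\rm post}\exp(md\langle b,u-\bar u\rangle^2/40)\le\sqrt2$ whenever $\|b\|\le1$. Cauchy–Schwarz now gives
$$\mathbb E_{\rm post}\exp\big(md\langle u,u'\rangle^2/240\big)\le\sqrt2\,e^{1/80}\le3.$$
This is (6) with $N=md/30$.

**Step 5: Cutting the chain.** In Lemma 2 we now have $\rho\le Ck/F$, so $\rho^kN\le n^{-1+o(1)}$. Applying the lemma conditionally, we may replace $\tilde X^1$ by $\tilde X^0$ at cost $o(1)$.

In the cut model, the data do not change if we reverse the signs of $u_0,\dots,u_{l-1}$ and $\xi_1,\dots,\xi_l$, keeping every $\zeta_j$ fixed. By (22), the cut model therefore has the same law for $u_0=v$ and $u_0=-v$. So the two data laws of Step 1 are at distance $o(1)$, as required. ∎

## Appendix A: Proofs of Technical Lemmas

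**Proof of Lemma 1.** We maximize a Gaussian density over centers and scales. The functional is a discrete analogue of the entropy of Colding and Minicozzi (2012). Put $t_0=8H/\epsilon^2$ and
$$\Phi(z,t)=t^{N/2}\sum_{x\in S}e^{-t\|x-z\|^2/2},\qquad z\in\mathbb R^p,\quad0\le t\le2t_0.$$
Projecting $z$ onto $\mathrm{conv}(S)$ does not decrease $\Phi$. So there is a maximizer $(x_0,t)$ with $x_0\in\mathrm{conv}(S)$.

At most one point of $S$ is at distance less than $\epsilon/2$ from any $z$. At scales in $[t_0,2t_0]$, the sum in $\Phi$ is therefore at most $1+|S|e^{-H}=2$. At those scales $\Phi\le2(4\sqrt H/\epsilon)^N$. For $z\in S$, on the other hand,
$$\Phi(z,D^{-2})\ge D^{-N}e^{H-1/2}>2(4\sqrt H/\epsilon)^N.$$
Hence $0<t<t_0$.

Draw $x\in S$ with probability proportional to $e^{-t\|x-x_0\|^2/2}$, and put $y=\sqrt t\,(x-x_0)$. Compare $\Phi(x_0,t)$ with $\Phi(x_0+b/\sqrt t,t)$ and with $\Phi(x_0,(1+a)t)$. This gives
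$$\mathbb Ee^{\langle b,y\rangle}\le e^{\|b\|^2/2},\qquad\mathbb Ee^{-a\|y\|^2/2}\le(1+a)^{-N/2}\quad(|a|<1). \tag{24}$$
Take $a=\pm N^{-1/2}$, and use $a-\log(1+a)\le a^2$. We obtain
$$\mathbb E\cosh\frac{\|y\|^2-N}{2\sqrt N}\le e^{1/2},$$
and hence $\mathbb E(\|y\|^2-N)^2\le6N$. Thus $\mathbb P(\|y\|^2\le2N)\ge1/2$.

Let $u$ be $y/\sqrt N$ conditioned on this event, and let $R=\sqrt{N/t}$. Conditioning at most doubles the expectation of a nonnegative variable. Since (24) implies $\mathbb E\langle b,y\rangle^2\le\|b\|^2$, this proves (7).

Finally, let $\|b\|^2\le2$, and let $g\sim N(0,1)$ be independent of $y$. Then
$$\mathbb Ee^{\langle b,y\rangle^2/8}=\mathbb Ee^{g\langle b,y\rangle/2}\le\mathbb Ee^{g^2/4}=\sqrt2. \tag{25}$$
Taking $b=u'$ and conditioning gives (6), because $2\sqrt2<3$. ∎

**Proof of Lemma 2.** Condition each of $\xi_1,\dots,\xi_k$ on $\|\xi_j\|^2\le2n$. This changes each of the two laws by at most $ke^{-n/8}$. Put $J=2k+1$ and
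$$w_{2j}=(N/32)^{1/4}u_j,\qquad w_{2j-1}=(32n)^{-1/4}\xi_j.$$
The vectors $w_0,\dots,w_J$ are independent. The two ends are fixed, and $\|w_0\|^4,\|w_J\|^4\le N$. By (6), and by the computation (25) for the $\xi_j$,
$$\mathbb E\,e^{4\langle w_j,w_j'\rangle^2}\le3\qquad(0<j<J). \tag{26}$$

Split $G$ into $J$ independent parts. Then $X^1$ is $J^{-1/2}$ times the sum, after suitable transpositions, of the matrices
$$O_j=\theta_jw_{j-1}w_j^\top+G_j,\qquad1\le j\le J.$$
The $G_j$ are independent standard Gaussian matrices, and $\theta_j^2\le32J\kappa\sqrt{n/N}\le\rho\le1$. The matrix $X^0$ is obtained by replacing $O_k$ with $G_k$. It suffices to compare the two laws of $(O_1,\dots,O_J)$.

Let $\pi_j$ be the posterior law of $w_j$ given $O_1,\dots,O_j$. Put
$$\Psi_j=\iint e^{\langle y,y'\rangle^2}d\pi_j(y)\,d\pi_j(y').$$
We show that $\mathbb E\log\Psi_j$ contracts along the chain. Bounding posterior overlaps by a second moment is familiar for a single spiked matrix (Banks et al., 2018). Here the bound is iterated.

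Condition on $O_1,\dots,O_{j-1}$. The pair $(w_{j-1},w_j)$ then has a product law $\pi$, whose factors are $\pi_{j-1}$ and the prior of $w_j$. Let $\mathcal L_{x,y}$ be the likelihood ratio of $\theta_jxy^\top+G_j$ against $G_j$, and let $\bar{\mathcal L}=\int\mathcal L_{x,y}\,d\pi$. Write $\mathbb E_0$ for expectation under pure noise. Then
$$\mathbb E_0\,\mathcal L_{x,y}\mathcal L_{x',y'}=\exp\big(\theta_j^2\langle x,x'\rangle\langle y,y'\rangle\big). \tag{27}$$
By the Cauchy–Schwarz and Jensen inequalities,
$$\begin{aligned}
\mathbb E[\Psi_j\mid O_1,\dots,O_{j-1}]&=\mathbb E_0[\bar{\mathcal L}\Psi_j]\le\big(\mathbb E_0[\bar{\mathcal L}^2\Psi_j^2]\big)^{1/2}\\
&\le\Big(\iint e^{2\langle y,y'\rangle^2+\theta_j^2\langle x,x'\rangle\langle y,y'\rangle}\,d\pi\,d\pi\Big)^{1/2}.
\end{aligned}$$
The exponent is at most $4\langle y,y'\rangle^2+\rho^2\langle x,x'\rangle^2/8$. By (26) and Jensen's inequality, the right side is at most $\sqrt3\,\Psi_{j-1}^{\rho^2/16}$. Therefore
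$$\mathbb E\log\Psi_j\le\tfrac12\log3+\frac{\rho^2}{16}\,\mathbb E\log\Psi_{j-1}.$$
Since $\log\Psi_0\le N$, induction gives $\mathbb E\log\Psi_j\le1+\rho^{2j}N$. In particular, $\mathbb E\log\Psi_{k-1}\le2$.

Define $\tilde\Psi$ in the same way from the posterior of $w_k$ given $O_{k+1},\dots,O_J$. The same argument, started from the other end, gives $\mathbb E\log\tilde\Psi\le2$.

The matrices $O_j$ with $j\ne k$ have the same joint law in both states. Given these matrices, $w_{k-1}$ and $w_k$ are independent. Use $\mathrm{KL}\le\log(1+\chi^2)$, (27), the inequality $ab\le(a^2+b^2)/2$ and Jensen's inequality. The divergence of state $1$ from state $0$ is then at most
$$\frac\rho2\big(\mathbb E\log\Psi_{k-1}+\mathbb E\log\tilde\Psi\big)\le2\rho.$$
Pinsker's inequality completes the proof. ∎

**Proof of Lemma 3.** The norm bound follows from the absolute row sums of $B_s-I$. Define $a>0$ by $\cosh a=1+1/(2\lambda^2)$, so that $a\le1/\lambda$.

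Rows $0,\dots,k-1$ of $B_1c^1=f_k$ show that $c_j^1$ is proportional to $\cosh(a(j+\frac12))$. Summing all rows gives $\sum_jc_j^1=1$. The matrix $B_0$ is block diagonal, so $c_j^0=0$ for $j<l$. For $j\ge l$, the entries $c_j^0$ are proportional to $\cosh(a(j-l+\frac12))$ and sum to one. Consecutive nonzero entries have ratio at most $e^a$. Hence $c_0^1\ge\eta$ and $c_l^0\ge\eta$.

Summing rows $0,\dots,l-1$ of $B_1c^1=f_k$ gives
$$\lambda^2(c_l^1-c_{l-1}^1)=\sum_{j<l}c_j^1\ge\eta.$$
Therefore
$$c_k^0-c_k^1=(c^0)^\top(B_1-B_0)c^1=\lambda^2c_l^0(c_l^1-c_{l-1}^1)\ge\eta^2.\qquad∎$$

## Appendix B: Proofs of Corollaries and Proposition 2

We use a volume comparison. If $\Theta$ contains a Euclidean ball of radius $b$ and dimension at least $N$, then
$$\varepsilon_N\ge b/e. \tag{28}$$

**Proof of Corollary 1.** Both $n/200$ and $\Lambda n$ are $n^{1+o(1)}$. Apply Theorems 1 and 2, together with $\omega(t\delta)\le t\omega(\delta)$ for $t\ge1$. ∎

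**Proof of Corollary 2.** As in Corollary 1, it suffices to show that $\varepsilon_N\approx\delta_n$ for integers $N\approx n$.

*The $\ell_q$ ball.* It contains an $N$-dimensional ball of radius $RN^{1/2-1/q}$. Schütt (1984) gives $\varepsilon_N\le CR(\log p/N)^{1/q-1/2}$.

*The nuclear norm ball.* It contains the Frobenius ball of radius $R/\sqrt{\lceil N/d\rceil}$ supported on $\lceil N/d\rceil$ columns. Sudakov's inequality gives $\varepsilon_N\le CR\sqrt{d/N}$.

*The cube and the spectral norm ball.* Each has volume at least that of $cRB_2^p$. For the cube this follows from Stirling's formula. For the spectral norm ball, it holds because a uniform point of the unit Frobenius ball has spectral norm at most $C/\sqrt d$ with probability at least $1/2$. Thus $cR\le\varepsilon_N\le R$ for $N\le p$.

*The ellipsoid.* It contains an $N$-dimensional ball of radius $RN^{-\alpha}$. Cover the first $\lfloor N/(C\log n)\rfloor$ coordinates by a volumetric net, and set the other coordinates to zero. This gives $\varepsilon_N\le CR(\log n/N)^\alpha$. ∎

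**Proof of Proposition 2.** The entropy bound is (28). The estimator is a sequential form of the polynomial approximation idea of Kong and Valiant (2018).

Use $k=\lceil\sqrt{\log n}\rceil$ disjoint batches $(X_j,Y_j)$ of size $n'=\lfloor n/k\rfloor$. Start from $\hat M_0=0$, and put
$$\hat M_j=\hat M_{j-1}+\frac1{\kappa n'}X_j^\top(Y_j-X_j\hat M_{j-1}).$$
Given $h=\hat M_{j-1}-M$, the next error has mean $(I-\Sigma/\kappa)h$. Its covariance is
$$\frac{(h^\top\Sigma h+\varsigma^2)\Sigma+\Sigma hh^\top\Sigma}{\kappa^2n'}\preceq\frac{2(1+\|h\|^2)}{n'}\,I.$$
So $V_j=\mathbb E(\hat M_j-M)(\hat M_j-M)^\top$ satisfies
$$V_j\preceq(I-\Sigma/\kappa)V_{j-1}(I-\Sigma/\kappa)+\frac{2(1+\mathrm{tr}\,V_{j-1})}{n'}\,I.$$
Taking traces gives $1+\mathrm{tr}\,V_j\le2(1+2p/n')^j$. Taking spectral norms then gives
$$\|V_k\|_{\rm op}\le e^{-2k/\kappa}+\frac{4k}{n'}(1+2p/n')^k=e^{-2k/\kappa}+n^{-3/4+o(1)}.$$
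By Chebyshev's inequality, an interval of the stated length about $\langle v,\hat M_k\rangle$ has the required coverage. ∎
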